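\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\mg}{\mathfrak{g}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\Rel}{\mathrm{Rel}}
\newcommand{\GG}{\overline{G}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathfrak{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\labelenumi}{\arabic{enumi})}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}

\begin{document}
\title{Exotic Diffeomorphism Groups and Gauge Groups\\ without One-Parameter Subgroups}
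\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the classical infinite dimensional Lie algebras neither force regularity nor determine their simply connected Lie groups. Specifically, let $G$ be the group of all, of the volume preserving, of the symplectic, or of the contact diffeomorphisms of a compact manifold; or let $G$ be a gauge group with compact connected non-abelian structure group. We construct a second Lie group multiplication on the Fr\'echet manifold $G$ that agrees with the usual one to infinite order at the identity, and for which every finitely generated subgroup is free. The resulting Lie group has the same Lie algebra as $G$, but no non-trivial continuous one-parameter subgroup. Milnor's questions on exponential maps, regularity, and uniqueness thus have negative answers for each of these Lie algebras; and the same follows for the Virasoro algebra and for smooth affine Kac--Moody algebras. Conversely, for the algebra of all vector fields and for gauge algebras, we show that the mere existence of an exponential map implies regularity.
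\end{abstract}

\tableofcontents

\section{Introduction}
When Milnor set up the theory of Lie groups modeled over complete locally convex spaces \cite{MIL}, he raised the following questions (cf.\ \cite{GL,NE,GN} for their history):
\begin{itemize}
\item[\bf A)] Does every such Lie group have an exponential map?
\item[\bf B)] Is every such Lie group regular?
\item[\bf C)] Are simply connected Lie groups with isomorphic Lie algebras isomorphic?
\end{itemize}
Han and Saluta \cite{HS} recently answered A) and B) in the negative, by means of Golod--Shafarevich algebras on non-metrizable spaces. One could still hope that such behaviour is caused by an unusual Lie algebra, and that the answers are positive for the Lie algebras that occur in geometry and physics. In this direction, Hanusch \cite{HAN} characterized regularity for Lie groups with asymptotic estimate Lie algebra, a class that includes the smooth loop algebras. His criterion still involves conditions on the group, and it is natural to ask whether they hold automatically.

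In this paper, we show that this hope fails already for the vector fields on the circle and for $C^\infty(S^1,\mathfrak{su}(2))$. In particular, we prove the following (cf.\ Theorem \ref{main}):
\vspace{6pt}

{\it Let $M$ be a compact connected manifold of positive dimension. The Fr\'echet manifold $\Diff(M)$ carries a Lie group multiplication whose Lie algebra is the usual algebra of smooth vector fields, and for which each finitely generated subgroup is free.}
\vspace{6pt}

\noindent
In this group, no non-zero element of the Lie algebra generates a one-parameter subgroup. Nevertheless, it shares with $\Diff(M)$ the underlying manifold and the Taylor expansion of the multiplication at the identity.

The new multiplication is a limit of conjugates $\Phi_i^{-1}(\Phi_i(x)\Phi_i(y))$ of the old one, in the spirit of the approximation by conjugation method of Anosov and Katok \cite{AK}. Each step treats finitely many nested balls, starting with the one that is bounded in the strongest norm. A ball that is bounded in $C^{2n+3}$ can be brought into general position by a perturbation that is small in $C^n$. We choose this perturbation so that it fixes all quotients $gh^{-1}$ of elements of the balls already treated. Rough perturbations then have no effect on the division of smoother elements, which makes the group laws converge. General position, in turn, makes the limit locally free.

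The material is arranged in the following way:
\begin{itemize}
\item Sect.\ \ref{results} reviews earlier work and contains the exact statements.
\item Sect.\ \ref{prelim} introduces the transformations by which we conjugate.
\item Sect.\ \ref{genpos} establishes the general position statement, cf.\ Proposition \ref{gp}.
\item Sect.\ \ref{exotic} constructs the new multiplication, and proves Theorem \ref{main}.
\item Sect.\ \ref{expo} derives regularity from the existence of an exponential map, cf.\ Theorem \ref{converse}.
\end{itemize}

\section{Precise Statement of the Results}
\label{results}
Lie groups are understood in Milnor's sense. A Lie group $H$ with Lie algebra $\mathfrak{h}$ is {\bf regular} if each $\phi\in C^\infty([0,1],\mathfrak{h})$ is the right logarithmic derivative of a curve starting at the identity, whose endpoint depends smoothly on $\phi$. It {\bf has an exponential map} if each element of $\mathfrak{h}$ is the initial velocity of a smooth one-parameter subgroup; no continuity of this map is required.

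Throughout, $M$ is a compact connected smooth manifold without boundary, with $\dim M\geq 1$. We write $e=\id_M$, and denote the flow of a vector field $v$ by $\Fl^v_t$. By a {\bf transformation group}, we mean a closed subgroup $G\subseteq\Diff(M)$ that is a regular Fr\'echet Lie group in the subspace topology, such that
\begin{itemize}
\item a curve in $G$ is smooth if and only if it is smooth as a curve in $\Diff(M)$,
\item the inclusion identifies the Lie algebra $\mg$ of $G$ with a closed subalgebra of that of $\Diff(M)$.
\end{itemize}
In particular, $\Fl^v_t\in G$ holds for $v\in\mg$. We call $G$ {\bf admissible} in each of the following cases:
\begin{itemize}
\item[\bf (I)] Each non-empty open subset of $M$ contains the support of some $0\neq v\in\mg$.
\item[\bf (II)] $M\to X$ is a principal $K$-bundle with $\dim X\geq1$, the Lie group $K$ is compact, connected, and non-abelian, and $G$ is the gauge group.
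\end{itemize}
Case (I) covers $\Diff(M)$, as well as the groups preserving a volume form ($\dim M\geq2$), a symplectic form, or a contact structure. Case (II) covers $C^\infty(X,K)$, hence loop groups. For the Lie group structures, we refer to Sect.\ 42 and 43 in \cite{KM}, and to Sect.\ III.2.5 in \cite{HAM}.

\subsection{State of the Art}
For regular Lie groups, Question C) has a positive answer, by Theorem 8.1 in \cite{MIL}:
\begin{known}
\label{milnor}
If $H$ is connected and simply connected and $H'$ is regular, then each continuous homomorphism between their Lie algebras is the differential of a unique smooth homomorphism $H\to H'$.
\end{known}
Building on \cite{RGM}, the following criterion was obtained in \cite{HAN}, to which we refer for the terminology (it is not used in our proofs).
\begin{known}
\label{hanusch}
For a Lie group with Mackey complete asymptotic estimate Lie algebra, regularity is equivalent to the group being both locally $\mu$-convex and Mackey complete.
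\end{known}
Theorems 1.1 and 1.2 in \cite{HS} provide the counterexamples mentioned above:
\begin{known}
There is a non-regular Lie group $H$ modeled over $\mathbb{C}^{(\mathbb{N})}$, such that $C^\infty(S^1,H)\rtimes\RR$ has no exponential map.
\end{known}
These groups are not Fr\'echet, and the statement does not address Question C). On the side of diffeomorphism groups, the closest result is due to Grabowski \cite{GRA}. He found non-trivial arcwise connected free subgroups whose non-trivial elements lie on no flow. The locally free subgroups constructed below are Lie groups, and their Lie algebra is all of $\mg$.

\subsection{Statement of the Results}
Our main result, proven in Sect.\ \ref{exotic}, is the following.
\begin{theorem}
\label{main}
Let $G$ be admissible. There exist a Lie group $G_*=(G,*)$ with underlying manifold $G$ and identity $e$, and an injective smooth homomorphism $\Phi\colon G_*\to G$, such that:
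\begin{enumerate}
\item For smooth curves $c,c'$ in $G$ with $c(0)=c'(0)=e$, the curves $\Phi(c)$ and $c*c'$ have the same infinite jets at $0$ as $c$ and $cc'$, respectively, in $\Diff(M)$. In particular, $\dd_e\Phi=\id$ holds, and the Lie algebra of $G_*$ is $\mg$.
\item Each finitely generated subgroup of $G_*$ is free.
\end{enumerate}
\end{theorem}

\begin{corollary}
\label{cor}
Let $G$ be admissible.
\begin{enumerate}
\item Each continuous homomorphism $\RR\to G_*$ is trivial. Thus, $G_*$ has no exponential map and is not regular.
\item The universal covering groups of the identity components of $G$ and $G_*$ are diffeomorphic and have the same Lie algebra, but are not isomorphic as topological groups.
\item Let $\pi\colon\widehat G\to G$ be a homomorphism of Fr\'echet Lie groups that is a smooth principal bundle over an open subgroup of $G$. Then, the Lie algebra of $\widehat G$ also belongs to a Lie group without exponential map.
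\end{enumerate}
\end{corollary}
\begin{proof}
An abelian subgroup of $G_*$ is torsion free and locally cyclic, so it embeds into $\mathbb{Q}$. If it is connected, it is therefore trivial. This shows 1). Then, covering groups of the identity component of $G_*$ have no non-trivial continuous one-parameter subgroup either, which shows 2). For 3), the pullback bundle $\{(x,g)\in G_*\times\widehat G\:|\:\Phi(x)=\pi(g)\}$ is a subgroup and a submanifold, whose Lie algebra is the graph of $\dd_e\pi$. By 1), its one-parameter subgroups lie in $\{e\}\times\ker\pi$.
\end{proof}

\begin{remark}
Part 3) applies to the Virasoro--Bott group and to the central extensions of loop groups \cite{PS}. Moreover, gauge algebras are complete and asymptotic estimate, because suitable multiples of the $C^n$-norms are submultiplicative. The conditions on the group in Theorem \ref{hanusch} thus cannot both be dropped, not even for $C^\infty(S^1,\mathfrak{su}(2))$.\hspace*{\fill}$\ddagger$
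\end{remark}

For the main examples, a non-regular group necessarily lacks an exponential map:
\begin{theorem}
\label{converse}
Let $G$ be a transformation group whose identity component is generated by $\{\Fl^v_1\:|\:v\in\mg\}$. Then, a Lie group with Lie algebra $\mg$ is regular if and only if it has an exponential map.
\end{theorem}
The hypothesis holds for $\Diff(M)$ as its identity component is simple \cite{TH}, and for gauge groups as their exponential maps are local diffeomorphisms at zero.

\section{Preliminaries}
\label{prelim}
In this section, $G$ is an arbitrary transformation group.

\subsection{Conventions}
We fix an embedding $M\subseteq\RR^d$, so that vector fields on $M$ and maps into $M$ are $\RR^d$-valued. The $C^n$-norms of such maps are denoted by $\|\cdot\|_0\leq\|\cdot\|_1\leq\dots$. For $f$ defined on $I\times M$, with $I:=[-1,1]$, we let $\|f\|_n:=\max\{\|\partial_t^jf(t,\cdot)\|_{n-j}\:|\:t\in I,\ j\leq n\}$. We will use the interpolation inequalities
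\begin{align}
\label{interp}
\|f\|_m\leq C_{n}\cdot\|f\|_0^{1-m/n}\cdot\|f\|_n^{m/n}\qquad\quad\forall\: 0\leq m\leq n.
\end{align}
Let $\GG$ be the closure of $G$ in the homeomorphism group of $M$. For $n\geq1$, a {\bf $C^n$-curve} is a $C^n$-map $c\colon I\times M\to M$ such that each $c(t):=c(t,\cdot)$ is a $C^n$-diffeomorphism contained in $\GG$. Products and inverses are taken for each $t$ separately, and diffeomorphisms are regarded as constant curves. We let $\CC$ denote the set of smooth curves with values in $G$, and define
\begin{align*}
\rho_n(c,c'):=\|c-c'\|_n+\|c^{-1}-c'^{-1}\|_n.
\end{align*}
Then, $\rho_0$ is a complete metric on the topological group $\GG$; topological notions for subsets of $\GG$ always refer to it. A set $B$ of $C^n$-curves is {\bf $n$-bounded} if $\sup_{c\in B}\rho_n(c,e)<\infty$ holds. We have the following standard facts, for $n\geq1$:
\begin{itemize}
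\item[i)] If $B$ is $n$-bounded, so are $B^{-1}$ and $BB$; and $(c,c')\mapsto cc'^{-1}$ is uniformly $\rho_0$-continuous on $B\times B$. This is the chain rule.
\item[ii)] The closure of an $(n+1)$-bounded subset of $\GG$ is compact and $n$-bounded, by the Arzel\`a--Ascoli theorem.
\item[iii)] If $B$ is $n$-bounded, then for small $\eps>0$, so is the set of $C^n$-curves with $\|\cdot\|_n$-distance at most $\eps$ from $B$. Indeed, their differentials on $M$ are uniformly invertible. Moreover, $\rho_0(c,c')\leq C_B\|c-c'\|_0$ holds for $c\in B$ and each curve $c'$, as the maps $c(t)^{-1}$ are uniformly Lipschitz.
\item[iv)] A sequence in $\CC$ that is Cauchy for each $\rho_n$ converges in $\CC$, because $G$ is closed in $\Diff(M)$.
\item[v)] A map between Fr\'echet manifolds is smooth if it preserves smooth curves, cf.\ 4.11 and 12.8 in \cite{KM}. By the exponential law (Sect.\ 42 in \cite{KM}), a map $G^k\to G$ is thus smooth if it sends $\CC^k$ into $\CC$.
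\end{itemize}

\subsection{Cylindrical Transformations}
Let $\bar p=(p_1,\dots,p_q)\in M^q$ and $v\in\mg$ be given, and let $\chi\in C^\infty(M^q,[0,1])$ vanish near $\bar p$. The time-one map of the vector field
\begin{align}
\label{field}
M^q\times M\ni(\bar y,y)\mapsto\chi(\bar y)\cdot(v(y_1),\dots,v(y_q),v(y))
\end{align}
applies $\Fl^v_{\tau(\bar y)}$ to each component, for a smooth function $\tau\colon M^q\to[0,1]$. Explicitly, $\tau(\bar y)=\sigma(1)$ holds for the solution of $\dot\sigma=\chi(\Fl^v_\sigma(\bar y))$ with $\sigma(0)=0$. We define the {\bf move}
\begin{align*}
\Lambda_v\colon\GG\to\GG,\qquad g\mapsto\Fl^v_{\tau(g(\bar p))}\circ g.
\end{align*}
This is a homeomorphism with inverse $\Lambda_{-v}$. It preserves $G$, and is the identity near $e$. Let $\EE$ be the group generated by all moves. It acts on $C^n$-curves and on $\CC$. For $\Psi\in\EE$, we let
\begin{align*}
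x\oslash_\Psi y:=\Psi^{-1}\big(\Psi(x)\Psi(y)^{-1}\big)
\end{align*}
be the division of the group structure transported by $\Psi$; and, for a set $B$ of curves, we define
\begin{align*}
\Delta_n(\Psi,\Psi';B):=\sup_{c,c'\in B}\big[\rho_n(\Psi(c),\Psi'(c))+\rho_n(c\oslash_\Psi c',c\oslash_{\Psi'}c')\big].
\end{align*}
In the {\bf $n$-topology} on $\EE$, a net $\Psi_\nu$ converges to $\Psi$ if $\|\Psi_\nu^{\pm1}(c)-\Psi^{\pm1}(c)\|_m\to0$ holds uniformly on each $m$-bounded set of curves, for $m=1,\dots,n$. These topologies become finer as $n$ grows. We accordingly speak of $n$-neighbourhoods.

\begin{lemma}
\label{top}
Let $n\geq1$ and $\Psi\in\EE$.
\begin{enumerate}
\item If $B$ is $n$-bounded, so is $\cN(B)\cup\cN^{-1}(B)$ for some $n$-neighbourhood $\cN$ of $\Psi$.
\item The $n$-topology is a group topology.
\item For fixed $\bar p$ and $\chi$, we have $\Lambda_v\to\id$ in the $n$-topology as $\|v\|_n\to0$.
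\item If $B$ is $(n+1)$-bounded, then $\Delta_n(\Psi',\Psi;B)\to0$ holds as $\Psi'\to\Psi$ in the $(n+1)$-topology.
\end{enumerate}
\end{lemma}
\begin{proof}
With the smooth map $U(\bar y,y):=\Fl^v_{\tau(\bar y)}(y)$, we have
\begin{align}
\label{subst}
\Lambda_v(c)(t,p)=U(c(t,p_1),\dots,c(t,p_q),c(t,p)).
\end{align}
Hence, $\Lambda_v$ is Lipschitz for $\|\cdot\|_0$, and Lipschitz for $\|\cdot\|_n$ on $n$-bounded sets. If $c$ runs through an $n$-bounded set, so does the curve $t\mapsto\Fl^v_{\tau(c(t)(\bar p))}$; thus, $\Lambda_v$ preserves $n$-boundedness by i). All elements of $\EE$ inherit these properties, and 1) follows from iii).

For 2), inversion is continuous by definition. Continuity of composition follows from 1), the Lipschitz property, and the decomposition
\begin{align*}
\Theta'\Psi'(c)-\Theta\Psi(c)=\big[\Theta'(\Psi'c)-\Theta(\Psi'c)\big]+\big[\Theta(\Psi'c)-\Theta(\Psi c)\big].
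\end{align*}
If $\|v\|_n\to0$, then \eqref{field} tends to zero in $C^n$. Its time-one map then tends to the identity in $C^n$, so that 3) follows from \eqref{subst}.

In 4), by 1) and i), the curves $\Psi'(c)$, $\Psi'(c)\Psi'(c')^{-1}$, and $c\oslash_{\Psi'}c'$ lie in a fixed $(n+1)$-bounded set, for $c,c'\in B$ and $\Psi'$ near $\Psi$. By i), iii), and the Lipschitz property of $\Psi^{-1}$, they converge uniformly for $\rho_0$ to the corresponding curves for $\Psi$. The claim follows from \eqref{interp}.
\end{proof}

\section{General Position}
\label{genpos}
In this section and the next, $G$ is admissible. That generic tuples of homeomorphisms generate free groups is a familiar application of Baire's theorem, cf.\ Proposition 4.5 in \cite{GHY}, and \cite{MAN}. We need a version that frees all elements of an infinite dimensional ball simultaneously. This is possible because the perturbation may be rougher than the ball.

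\subsection{Avoidable Relations}
A closed set $Z\subseteq\GG^k$ is {\bf avoidable} if for all $n\geq1$, $\eps>0$, and each $(2n+3)$-bounded $B\subseteq\GG$, there exists $v\in\mg$ with $\|v\|_n\leq\eps$ and
\begin{align*}
(\Fl^v_1\circ g_1,g_2,\dots,g_k)\notin Z\qquad\quad\forall\: g_1,\dots,g_k\in B.
\end{align*}
In both admissible cases, we will define {\bf independence} of families in $\GG$ so that the following holds. A subset is called independent if it is so as a family indexed by itself.

\begin{proposition}
\label{indep}
The empty family is independent, and each independent family is a free basis of the group it generates. Moreover, there is a countable collection $\cZ$ of avoidable sets with the following property. If $(g_a)_{a\in A}$ is not independent, but its restriction to $A_0\subseteq A$ is, then $(g_{a_1},\dots,g_{a_k})\in Z$ holds for some $Z\in\cZ$ and distinct indices $a_1,\dots,a_k\in A$ with $a_1\notin A_0$.
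\end{proposition}

Case (I) relies on the following observation.
\begin{lemma}
\label{rough}
Assume {\rm (I)}. Let $b\subseteq M$ be open and non-empty, $n\geq1$, and $\eps>0$. Then, $\|\Fl^v_1\|_{2n+3}$ is unbounded on the set of $v\in\mg$ with $\supp(v)\subseteq b$ and $\|v\|_n\leq\eps$.
\end{lemma}
\begin{proof}
Assume that it is bounded. For $v$ in this set, the maps $v_j:=2^j(\Fl^v_{2^{-j}}-e)\colon M\to\RR^d$ then satisfy $\|v_j-v\|_0\leq C2^{-j}$ and $\|v_j\|_{2n+3}\leq C2^j$, with $C$ independent of $v$ and $j\geq0$. By \eqref{interp}, we have
\begin{align*}
\|v_{j+1}-v_j\|_{n+1}\leq C'\cdot2^{-j/(2n+3)}.
\end{align*}
Summation bounds $\|v\|_{n+1}$ uniformly. The $\eps$-ball in the space $\{v\in\mg\:|\:\supp(v)\subseteq b\}$, normed by $\|\cdot\|_n$, is therefore precompact. This is impossible, because $b$ contains infinitely many disjoint open sets, so that this space is infinite dimensional by (I).
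\end{proof}

\begin{proof}[Proof of Proposition \ref{indep} in Case {\rm (I)}]
We call a family independent if for each non-trivial reduced word in the indices, the corresponding homeomorphism has a fixed point set with empty interior. The first sentence of the claim is then clear.

Let $\mu=s_m\cdots s_1$ be a cyclically reduced word in letters $x_1^{\pm1},\dots,x_k^{\pm1}$ with $s_m=x_1$, and write $\mu_j:=s_j\cdots s_1$. For $b\neq\emptyset$ in a fixed countable base of $M$, we define
\begin{align*}
Z(\mu,b):=\big\{\bar g\in\GG^k\:\big|\:\mu(\bar g)|_b=\id_b\ \text{ and }\ \mu_j(\bar g)(b)\subseteq M\setminus b\ \text{ for }1\leq j<m\big\}.
\end{align*}
These closed sets form $\cZ$.

For a family as in the claim, let $\mu$ be a shortest non-trivial reduced word that fixes a non-empty open set pointwise. It is cyclically reduced, and involves an index $a_1\notin A_0$. After inverting and cyclically permuting, we can assume that $a_1$ is its leftmost letter. By minimality, the fixed point sets of $\mu_1,\dots,\mu_{m-1}$ are nowhere dense. Some interior fixed point of $\mu$ is thus moved by all of them. For a small basic neighbourhood $b$ of this point, the tuple of the elements involved lies in $Z(\mu,b)$.

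To show that $Z(\mu,b)$ is avoidable, let $u=\Fl^v_1$ with $\supp(v)\subseteq b$, and assume that $\bar g':=(ug_1,g_2,\dots,g_k)$ lies in $Z(\mu,b)$ for some $\bar g\in B^k$. For $p_0\in b$, the points $p_j:=\mu_j(\bar g')(p_0)$ with $1\leq j<m$ lie outside $b$, and are thus fixed by $u$.
\begin{itemize}
\item If $s_j=x_1$ with $j<m$, then $g_1(p_{j-1})=u^{-1}(p_j)=p_j$ holds.
\item If $s_j=x_1^{-1}$, then $j\geq2$ as $\mu$ is cyclically reduced. Hence, $p_j=g_1^{-1}u^{-1}(p_{j-1})=g_1^{-1}(p_{j-1})$.
\end{itemize}
Consequently, $u$ enters only in the last step, and we have $p_0=u(\mu(\bar g)(p_0))$. Thus, $u^{-1}$ equals $\mu(\bar g)$ on $b$, and $e$ outside $\supp(v)$. This bounds $\|\Fl^{-v}_1\|_{2n+3}$ in terms of $B$ and $\mu$ alone. Lemma \ref{rough} provides some $v$ with $\|v\|_n\leq\eps$ that violates this bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{indep} in Case {\rm (II)}]
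We trivialize the bundle over an open dense set $X_0\subseteq X$, namely the union of a maximal disjoint family of trivializing open sets. Each $g\in\GG$ then acts by $(x,z)\mapsto(x,g(x)z)$ for a continuous map $g\colon X_0\to K$. We realize $K$ as a group of orthogonal matrices, and ``polynomial'' refers to the matrix entries.

We call $(g_a)$ independent if for all distinct $a_1,\dots,a_k$ and each polynomial $F$ with $F|_{K^k}\neq0$, the function $x\mapsto F(g_{a_1}(x),\dots,g_{a_k}(x))$ vanishes on no non-empty open subset of $X_0$. The group $K$ contains $\mathrm{SU}(2)$ or $\mathrm{SO}(3)$, hence free groups of each finite rank. No non-trivial word thus equals the identity on all of $K^k$, and the first sentence of the claim follows.

Let $Y$ belong to a fixed basis of the Lie algebra of $K$, and define the polynomial
\begin{align*}
(\partial_{j,Y}F)(z_1,\dots,z_k):=\tfrac{\dd}{\dd t}\big|_{t=0}F(z_1,\dots,\exp(tY)z_j,\dots,z_k).
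\end{align*}
Let $R\geq1$ be an integer, and let $b$ belong to a countable family of compact coordinate balls in $X_0$ that contains a neighbourhood base of each point. We let $Z(k,Y,R,b)$ consist of all $\bar g\in\GG^k$ for which there is a polynomial $F$, with degree and coefficients bounded by $R$, such that
\begin{align*}
F(\bar g(x))=0\qquad\text{and}\qquad|(\partial_{1,Y}F)(\bar g(x))|\geq1/R\qquad\quad\forall\: x\in b.
\end{align*}
These sets form $\cZ$. They are closed, as $F$ ranges over a compact set.

For a family as in the claim, let $F(\bar z,\bar y)$ be a polynomial that witnesses dependence on the open set $V$. Here, $\bar y$ collects the variables that belong to $A_0$, and $\bar z$ the others. Assume that all iterated derivatives of $F$ by the operators $\partial_{j,Y}$ in the $\bar z$-variables vanish along the family on $V$. Since $K$ is connected and $F$ is analytic, $F(\bar z,\cdot)$ then vanishes along the subfamily on $V$, for each fixed tuple $\bar z$ in $K$. For $\bar z$ with $F(\bar z,\cdot)\neq0$, this contradicts independence of the subfamily. Hence, some iterated derivative $F'$ (possibly $F$) vanishes along the family on $V$, while $\partial_{j,Y}F'$ does not, for some $\bar z$-variable $z_j$. Putting this variable first, the tuple lies in one of the sets $Z(k,Y,R,b)$.

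To show avoidability, let $v=f\cdot Y$ for a smooth function $f$ supported in the interior of $b$, with $|f|\leq1$. Assume that $(\Fl^v_1g_1,g_2,\dots,g_k)$ lies in $Z(k,Y,R,b)$, with $\bar g\in B^k$ and polynomial $F$. The function
\begin{align*}
\Xi(x,t):=F(\exp(tY)g_1(x),g_2(x),\dots,g_k(x))
\end{align*}
is bounded in $C^{n+1}(b\times I)$, independently of $F$ and $\bar g$. We have $\Xi(x,f(x))=0$ as well as $|\partial_t\Xi(x,f(x))|\geq1/R$ on $b$. Implicit differentiation thus gives a uniform bound for $\|f\|_{n+1}$. There are functions $f$ with arbitrarily small $\|f\|_n$ that violate this bound.
\end{proof}

\subsection{Simultaneous Perturbation}
\begin{proposition}
\label{gp}
Let $n\geq2$, and let $C\subseteq D\subseteq\GG$ be compact and $(2n+3)$-bounded, with $e\in C$. Let $A\subseteq C$ be independent, and $\cV$ an $n$-neighbourhood of $\id\in\EE$. Then, there is an independent set $A'\supseteq A$ such that $S:=C\cup A'$ has the following properties:
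\begin{enumerate}
\item $S$ is compact and $(n-1)$-bounded.
\item For each neighbourhood $O$ of $S$, there is some $\Theta\in\cV$ with $\Theta(D)\subseteq O$ that is the identity on a neighbourhood of $C$ in $\GG$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma \ref{top}, we can assume that $\cV$ is open and that $\cV(D)$ is $n$-bounded. Let $\mathcal{E}$ be the set of those $\Theta\in\cV$ that are the identity near $C$. Let $\mathcal{U}$ be the closure of $\{\Theta|_D\:|\:\Theta\in\mathcal{E}\}$ in $C(D,\GG)$. This is a non-empty complete metric space under the uniform metric.

Consider the pairs $(P,Q)$ with $C\subseteq Q$ that are of the form
\begin{align*}
P=\{g\in D\:|\:\rho_0(g,a)\leq\delta\},\qquad\quad Q=\{g\in D\:|\:\rho_0(g,a)\geq2\delta\},
\end{align*}
for rational $\delta>0$, and $a$ in a fixed countable dense subset of $D$. For such a pair, and for $Z\in\cZ$ with $Z\subseteq\GG^k$, the set
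\begin{align*}
\mathcal{Y}(P,Q,Z):=\{\theta\in\mathcal{U}\:|\:(\theta(P)\times\theta(Q)^{k-1})\cap Z\neq\emptyset\}
\end{align*}
is closed by compactness. We claim that it is nowhere dense.

Let $\Theta\in\mathcal{E}$. Each pair in the compact set $\Theta(P)\times\Theta(Q)$ consists of two homeomorphisms that differ at some point. Hence, there is a finite tuple $\bar p\in M^q$ such that $g\mapsto g(\bar p)$ sends $\Theta(P)$ and $\Theta(Q)$ to disjoint compact sets. We choose $\chi$ equal to $1$ near the first set, and to $0$ near the second. As $e\in C\subseteq\Theta(Q)$ holds, the moves $\Lambda_v$ are defined. They are the identity near $\Theta(Q)$, and for small $\|v\|_0$ we have
\begin{align*}
\Lambda_v(g)=\Fl^v_1\circ g\qquad\quad\forall\: g\in\Theta(P).
\end{align*}
By Lemma \ref{top}, $\Lambda_v\Theta$ lies in $\mathcal{E}$ for small $\|v\|_n$, and tends to $\Theta$ uniformly on $D$ as $\|v\|_n\to0$. Since $\Theta(D)$ is $(2n+3)$-bounded and $Z$ is avoidable, there are $v$ with arbitrarily small $\|v\|_n$ and $\Lambda_v\Theta|_D\notin\mathcal{Y}(P,Q,Z)$. This proves the claim.

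By Baire's theorem, some $\theta\in\mathcal{U}$ lies in none of these countably many sets. It fixes $C$ pointwise. The family $(\theta(g))_{g\in A\cup(D\setminus C)}$ is independent. Otherwise, Proposition \ref{indep} would provide distinct $g_1,\dots,g_k\in D$ with $g_1\notin C$ and $(\theta(g_1),\dots,\theta(g_k))\in Z\in\cZ$; and some pair $(P,Q)$ has $g_1\in P$ and $g_2,\dots,g_k\in Q$.

We let $A':=A\cup\theta(D\setminus C)$, so that $S=\theta(D)$ holds. This compact set lies in the closure of $\cV(D)$, which gives 1) by ii). Part 2) holds because $\theta\in\mathcal{U}$.
\end{proof}

\section{The Exotic Multiplication}
\label{exotic}
We now prove Theorem \ref{main}. Let $n_1:=2$ and $n_{l+1}:=2n_l+4$, so that $n_l\geq l+1$ holds. We define
\begin{align*}
K_l(R):=\{c\in\CC\:|\:\rho_{n_{l+1}}(c,e)\leq R\}\qquad\quad\forall\: l\geq1,\ R>0.
\end{align*}
These sets decrease with $l$ and increase with $R$. We let $K_l^0(R)\subseteq G$ denote the set of constant curves in $K_l(R)$; it contains the values of all curves in $K_l(R)$.

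\subsection{The Inductive Step}
\begin{proposition}
\label{step}
Let $\Psi_0\in\EE$, $\eps>0$, and an integer $L\geq1$ be given. There is a compact set $S\subseteq\GG$, consisting of words of length at most $2^L$ in an independent set, with the following property. For each neighbourhood $O$ of $S$, there exists $\Psi\in\EE$ with
\begin{align*}
\Psi(K_1^0(L))\subseteq O\qquad\text{and}\qquad\Delta_l(\Psi,\Psi_0;K_l(L))\leq\eps\qquad\forall\: l=1,\dots,L.
\end{align*}
\end{proposition}
\begin{proof}
Write $K_l:=K_l(L)$ and $K_l^0:=K_l^0(L)$ for $l\leq L$, and let $K_{L+1}=K^0_{L+1}:=\{e\}$. By Lemma \ref{top}, we can choose, in order of increasing $l$, $n_l$-neighbourhoods $\cN_l$ of $\Psi_0$ and $\cV_l$ of $\id$, such that for $l=1,\dots,L$:
\begin{itemize}
\item[a)] $\Delta_l(\Psi,\Psi_0;K_l)\leq\eps$ holds for each $\Psi\in\cN_l$,
\item[b)] $\cV_l\cdot\cN_{l+1}\subseteq\cN_l$,
\item[c)] $\cN_{l+1}(K_l^0)$ is $n_{l+1}$-bounded.
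\end{itemize}
For $l=L+1,\dots,1$, we construct a compact $(n_l-1)$-bounded set $S_l\ni e$ that consists of words of length at most $2^{L+1-l}$ in an independent set $A_l\subseteq S_l$, such that:
\begin{itemize}
\item[$(*)_l$] For each neighbourhood $O$ of $S_l$, there is some $\Psi\in\cN_l$ with $\Psi(K_l^0)\subseteq O$ and $\Delta_j(\Psi,\Psi_0;K_j)\leq\eps$ for $l\leq j\leq L$.
\end{itemize}
Then, $S:=S_1$ proves the claim. We start with $S_{L+1}:=\{e\}$, $A_{L+1}:=\emptyset$, and $\Psi:=\Psi_0$.

Assume that $S_{l+1}$ and $A_{l+1}$ are given. By i), ii), and c), the sets
\begin{align*}
C:=S_{l+1}S_{l+1}^{-1}\qquad\text{and}\qquad D:=C\cup\overline{\cN_{l+1}(K_l^0)}
\end{align*}
are compact and $(2n_l+3)$-bounded. We apply Proposition \ref{gp} with $n=n_l$, $A=A_{l+1}$, and $\cV=\cV_l$. This yields $A_l$ and $S_l=C\cup A_l$, with the required bounds.

Let $O$ be a neighbourhood of $S_l$. We choose $\Theta\in\cV_l$ with $\Theta(D)\subseteq O$ that is the identity on a neighbourhood $O'$ of $C$. By compactness, $S_{l+1}$ has a neighbourhood $O''$ with $O''(O'')^{-1}\subseteq O'$; in particular, $O''\subseteq O'$. Let $\Psi'\in\cN_{l+1}$ be as in $(*)_{l+1}$ for $O''$, and set $\Psi:=\Theta\Psi'$. Then, we have $\Psi(K_l^0)\subseteq\Theta(D)\subseteq O$. By b) we have $\Psi\in\cN_l$, so that a) gives the estimate for $j=l$.

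For $c,c'\in K_{l+1}$, the curves $\Psi'(c)$ and $\Psi'(c)\Psi'(c')^{-1}$ take values in $O'$, where both $\Theta$ and $\Theta^{-1}$ are the identity. Hence,
\begin{align*}
\Psi(c)=\Psi'(c)\qquad\text{and}\qquad c\oslash_\Psi c'=c\oslash_{\Psi'}c'\qquad\quad\forall\: c,c'\in K_{l+1}.
\end{align*}
Since $K_j\subseteq K_{l+1}$ holds for $j>l$, the remaining estimates are inherited from $\Psi'$.
\end{proof}

\subsection{Passage to the Limit}
Let $F_k$ be the free group of rank $k$. For $\bar a\in\GG^k$, we denote the kernel of the corresponding homomorphism $F_k\to\GG$ by $\Rel(\bar a)$. Distances between tuples refer to the maximum of $\rho_0$ over the components.

Let $\mathcal{T}(k,i)$ be the set of kernels of those homomorphisms from $F_k$ to a free group that send each generator to a word of length at most $2^i$. This set is finite, because at most $k2^i$ basis elements are involved. For $N\in\mathcal{T}(k,i)$, the group $F_k/N$ is free of rank at most $k$, by the Nielsen--Schreier theorem. In particular, $N$ is the normal closure of a finite set. We fix $\lambda_i\geq i$ such that, for $k\leq i$, each member of $\mathcal{T}(k,i+1)$ is normally generated by words of length at most $\lambda_i$.

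Starting with $\Phi_0:=\id$ and $\eps_1:=1$, we make the following choices for $i=1,2,\dots$, in this order.
\begin{itemize}
\item We let $S_i$ be the set from Proposition \ref{step} for $\Psi_0=\Phi_{i-1}$, $\eps=\eps_i$, and $L=i$. Then, $\Rel(\bar b)\in\mathcal{T}(k,i)$ holds for each $\bar b\in S_i^k$.
\item We choose $0<\eta_i\leq\eps_i$ with the following property:
\begin{itemize}
\item[$(\mathrm{R}_i)$] If $k\leq i$ and $\bar b\in\GG^k$ has distance at most $3\eta_i$ from $S_i^k$, then some $\bar b'\in S_i^k$ within distance $\eps_i$ of $\bar b$ satisfies all relations of $\bar b$ of length at most $\lambda_i$.
\end{itemize}
If no such $\eta_i$ existed, a sequence of counterexamples, with constant $k$ and a constant set of relations of length at most $\lambda_i$, would converge to some $\bar b'\in S_i^k$. This tuple would satisfy these relations, a contradiction.
\item We use Proposition \ref{step} to choose $\Phi_i\in\EE$ with
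\begin{align}
\label{near}
\dist(\Phi_i(x),S_i)&\leq\eta_i\qquad\quad\forall\: x\in K_1^0(i),\\
\label{cauchy}
\Delta_l(\Phi_i,\Phi_{i-1};K_l(i))&\leq\eps_i\qquad\quad\forall\: l=1,\dots,i.
\end{align}
\item As $\Phi_i^{-1}$ is continuous and fixes $e$, we can choose $0<\eps_{i+1}\leq\eta_i/2$ with
\begin{align}
\label{inj}
\rho_0(x,e)\geq1/i\qquad\Longrightarrow\qquad\rho_0(\Phi_i(x),e)\geq3\eps_{i+1}.
\end{align}
\end{itemize}
By construction, we have
\begin{align}
\label{tail}
\textstyle\sum_{j>i}\eps_j\leq2\eps_{i+1}\leq\eta_i.
\end{align}

\begin{proof}[Proof of Theorem \ref{main}, except for Part 2)]
Write $\oslash_i:=\oslash_{\Phi_i}$. By \eqref{cauchy}, for all $l$ and $R$, the sequences $\Phi_i(c)$ and $c\oslash_ic'$ are $\rho_l$-Cauchy, uniformly for $c,c'\in K_l(R)$. By iv), they converge in $\CC$ for all $c,c'\in\CC$. The pointwise limits
\begin{align*}
\Phi:=\lim_i\Phi_i\colon G\to G\qquad\text{and}\qquad\oslash:=\lim_i\oslash_i\colon G\times G\to G
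\end{align*}
thus exist, and are smooth by v).

A convergent sequence in $G$ is $n$-bounded for each $n$. Hence, $x_i\to x$ and $y_i\to y$ in $G$ imply $\Phi_i(x_i)\to\Phi(x)$ and $x_i\oslash_iy_i\to x\oslash y$ in $G$. Identities between compositions of these maps therefore pass to the limit. Each $\oslash_i$ is the division of a group with identity $e$. Consequently,
\begin{align*}
x*y:=x\oslash(e\oslash y)
\end{align*}
defines a Lie group $G_*$ with identity $e$ and inversion $y\mapsto e\oslash y$; and $\Phi\colon G_*\to G$ is a homomorphism. If $x\neq e$, then for large $i$ we have $x\in K_1^0(i)$ and $\rho_0(x,e)\geq1/i$. By \eqref{cauchy}, \eqref{inj}, and \eqref{tail}, we obtain $\rho_0(\Phi(x),e)\geq\eps_{i+1}$. Thus, $\Phi$ is injective.

Let $c,c'\in\CC$ with $c(0)=c'(0)=e$. Each $\Phi_i$ is the identity near $e$, so that $\Phi_i(c)=c$ and $c\oslash_ic'=cc'^{-1}$ hold near $t=0$. As all derivatives converge, $\Phi(c)$ and $c\oslash c'$ have the same jets at $0$ as $c$ and $cc'^{-1}$. Applying this twice gives the statement for $c*c'$. In particular, the Lie algebra homomorphism $\dd_e\Phi$ is the identity, so that the two Lie brackets coincide.
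\end{proof}

\subsection{Local Freeness}
\begin{proof}[Proof of Part 2) of Theorem \ref{main}]
Let $x_1,\dots,x_k\in G$, and $\bar a:=(\Phi(x_1),\dots,\Phi(x_k))$. Since $\Phi$ is injective, it suffices to show that $F_k/\Rel(\bar a)$ is free. We choose $i_0\geq k$ with $x_1,\dots,x_k\in K_1^0(i_0)$. By \eqref{near}, \eqref{cauchy}, and \eqref{tail}, we have
\begin{align*}
\dist(\bar a,S_i^k)\leq2\eta_i\qquad\quad\forall\: i\geq i_0.
\end{align*}
Fix $j\geq i_0$, and let $\bar b_{j+1}:=\bar a$. For $i=j,\dots,i_0$, we obtain $\bar b_i\in S_i^k$ by applying $(\mathrm{R}_i)$ to $\bar b_{i+1}$. This is possible, because inductively $\bar b_{i+1}$ has distance at most $\sum_{i'>i}\eps_{i'}\leq\eta_i$ from $\bar a$. Then:
\begin{itemize}
\item $\bar b_i$ has distance at most $2\eps_i$ from $\bar a$.
\item $\Rel(\bar b_j)$ contains all elements of $\Rel(\bar a)$ of length at most $j$.
\item $\Rel(\bar b_{i+1})\subseteq\Rel(\bar b_i)$ holds for $i_0\leq i<j$, by the choice of $\lambda_i$.
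\end{itemize}
The tuples $\bar b_i$ depend on $j$, but $\Rel(\bar b_i)$ lies in the finite set $\mathcal{T}(k,i)$. Along a diagonal sequence $j\to\infty$, it is thus eventually equal to some $N_i$, for each $i\geq i_0$. We obtain
\begin{align*}
N_{i_0}\supseteq N_{i_0+1}\supseteq{\dots}\supseteq\Rel(\bar a).
\end{align*}
The free group $F_k/N_{i+1}$ surjects onto the free group $F_k/N_i$. The ranks are therefore non-decreasing and at most $k$, hence eventually constant. Since free groups of finite rank are Hopfian, $N_i=N$ is independent of $i$ for large $i$. Now, $\bar a$ is a limit of tuples $\bar b$ with $\Rel(\bar b)=N$, so that $N\subseteq\Rel(\bar a)$ holds. Hence, $\Rel(\bar a)=N$, and $F_k/N$ is free.
\end{proof}

\section{Regularity and the Exponential Map}
\label{expo}
\begin{proof}[Proof of Theorem \ref{converse}]
Regular Lie groups have exponential maps. For the converse, let $H$ be a Lie group with Lie algebra $\mg$ that has an exponential map. Both properties are unaffected by passing to the identity component and by smooth coverings. We can thus assume that $G$ is connected, and that $H$ is connected and simply connected.

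Theorem \ref{milnor} provides a smooth homomorphism $\pi\colon H\to G$ with $\dd_e\pi=\id$. We have $\pi(\exp_H(v))=\Fl^v_1$, so that $\pi$ is surjective. Both groups are separable, metrizable, and locally completely metrizable, hence Polish. By the open mapping theorem for Polish groups (Theorem 1.2.6 in \cite{BK}), $\pi$ is open.

We choose charts of $H$ and $G$ with values in $\mg$ that send the identity to $0$ and have differential $\id$ there. Let $f$ represent $\pi$ in these charts, so that $f(0)=0$ and $\dd_0f=\id$. Given $n$, Taylor's formula and continuity of $\dd^2f$ provide $m$ and a zero neighbourhood on which
\begin{align}
\label{taylor}
\|f(x)-x\|_n\leq C\|x\|_m^2\stackrel{\eqref{interp}}{\leq}C'\|x\|_0\|x\|_{2m}.
\end{align}
In particular, $\|x\|_0\leq2\|f(x)\|_0$ holds near $0$. The kernel of $\pi$ is thus discrete, and $\pi$ is a topological covering.

Let $\gamma$ be a continuous lift of a smooth curve $c$ in $G$. For fixed $t$, let $x(h)$ be the chart value of $\gamma(t+h)\gamma(t)^{-1}$. Then, $x(h)\to0$ holds for $h\to0$, and $h\mapsto f(x(h))$ is smooth. We obtain $\|x(h)\|_0=O(h)$; and then, by \eqref{taylor}, $\|f(x(h))-x(h)\|_n=o(h)$ for each $n$. Hence, $\gamma$ is differentiable, with the same right logarithmic derivative as $c$. In charts, it thus solves a differential equation with smooth right hand side, and is smooth by induction. By v), the local inverses of $\pi$ are smooth. Consequently, $H$ is a smooth covering group of the regular Lie group $G$, and is therefore regular.
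\end{proof}

\end{document}
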